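# Closed geodesics of the Brownian sphere and the geometry of baby universes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Brownian sphere, the scaling limit of random planar quadrangulations, has a canonical decomposition into a mother universe and nested baby universes. The necks are its isometrically embedded circles. They never cross, they surround almost every point at arbitrarily small scales, and they are exactly the limits of the macroscopic isometric cycles of large quadrangulations. We then prove an exact factorization: given the length of a neck, its two sides are independent rescaled copies of a single random surface, the "Brownian hemisphere". The baby universes therefore form a self-similar branching process. We deduce the area law predicted by Jain and Mathur, and show that the mean number of necks longer than $\varepsilon$ grows like $\varepsilon^{-4}$.

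## 1. Introduction

### 1.1. The problem

A uniform planar quadrangulation with $n$ faces, with distances multiplied by $(9/8n)^{1/4}$, converges to a random metric space called the Brownian sphere, or Brownian map [2,3]. In two-dimensional quantum gravity, this surface is pictured as a "mother universe" carrying a hierarchy of "baby universes" attached by necks. Jain and Mathur [4] argued that the hierarchy is self-similar, and that a thin neck separates areas $v$ and $v'$ with weight $(vv')^{\gamma_{\rm string}-2}$, where $\gamma_{\rm string}=-1/2$.

The picture is rigorous for necks of minimal length. Cutting a quadrangulation along its cycles of length 2 leaves one component with about $n/3$ faces [5]. Bouttier and Guitter [1] computed the distance statistics of this component and of the outgrowths, called minbus. Minbus, however, vanish in the scaling limit [1,6]. The conclusion of [1] therefore asks for a baby universe structure with necks of length of order $n^{1/4}$. It also identifies the obstacle: longer cycles overlap, and one needs a canonical rule for choosing among them.

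Several related constructions have appeared since. Short separating cycles were estimated in [7], and maps were cut along cycles that are shortest relative to marked points or faces in [8]. Decompositions into independent pieces are known along the level lines of the distance to a base point [9], and along an additional SLE loop [10]. These decompositions depend on extra data, and the last two use fractal curves.

Here we give a rule that uses the metric alone, and we determine the independence structure of the resulting pieces. A *neck* of length $\ell$ is the image of an isometric embedding of the circle $\mathbb R/\ell\mathbb Z$. In other words, it is a closed geodesic with no shortcut. Its *sides* are the two closed disks that it bounds. A set is *convex* if it contains every geodesic between two of its points.

We write $|A|$ for the area of $A$. We denote by $\mathbf Q$ the measure under which the total area has density proportional to $v^{-7/2}$ and, given its area, the surface $S$ is a Brownian sphere.

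**Theorem 1.** *The following holds $\mathbf Q$-almost everywhere.*

- *(a) For each $\varepsilon>0$, finitely many necks have length at least $\varepsilon$. Necks and their sides are convex, and each neck lies in one side of any other neck.*
- *(b) Almost every point is interior to sides of arbitrarily small diameter.*
- *(c) Each neck has a side of strictly smaller area, called a baby universe. Two baby universes are nested or have disjoint interiors, and each lies in finitely many others. Removing all their interiors leaves a nonempty convex set of zero area, the mother universe.*

A cycle of a graph is *isometric* if the graph distance between any two of its vertices is attained along the cycle.

**Theorem 2.** *Almost every $S$ has the following property. Let $G_n$ be finite connected graphs, with edges of a common length tending to $0$, that converge to $S$ in the Hausdorff sense inside a compact metric space. Then every neck is a limit of isometric cycles of $G_n$, and every limit of positive length of such cycles is a neck. If the $G_n$ are planar quadrangulations, the sides converge as well.*

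In particular, the rescaled length of the longest isometric cycle of a uniform quadrangulation converges in law to that of the longest neck.

Our main result describes the two sides of a neck. Parametrize the neck by arclength, with a uniform origin and direction. Each side is then a metric measure space with a parametrized boundary. Define a measure on pairs of such spaces by

$$\Pi[F]=\mathbf Q\Big[\sum F(D,D')\Big],\tag{1.1}$$

where we sum over all necks and both orderings of their sides, and average over the parametrization.

**Theorem 3.** *There are a constant $c\in(0,\infty)$ and a probability measure $\mathbf H$ on disks of perimeter $1$ such that*

$$\Pi=c\int_0^\infty \frac{d\ell}{\ell^{11}}\;\mathbf H_\ell\otimes\mathbf H_\ell ,\tag{1.2}$$

*where $\mathbf H_\ell$ is obtained from $\mathbf H$ by multiplying distances by $\ell$ and areas by $\ell^4$.*

We call $\mathbf H$ the law of the *Brownian hemisphere*. Since the boundaries are parametrized, (1.2) also says that the two sides are glued with a uniform twist.

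In a hemisphere $D$, let $D_1,D_2,\dots$ be the maximal disks bounded by necks other than $\partial D$, with independent uniform boundary parametrizations. Let $\ell_i$ be their perimeters, $U$ the complement of their interiors, and $V=|D|$.

**Theorem 4.** *Under $\mathbf H$:*

- *(a) Given $U$ with its boundary curves, the $D_i$ are independent with laws $\mathbf H_{\ell_i}$.*
- *(b) The function $\Lambda(s)=\mathbf H[\sum_i\ell_i^s]$ satisfies $\Lambda(s)=\Lambda(10-s)$ and $\Lambda(4)=\Lambda(6)=1$.*
- *(c) We have $\mathbf H(V>x)\sim\kappa x^{-3/2}$ as $x\to\infty$, for some $\kappa\in(0,\infty)$.*

*Consequently, as $\varepsilon\to0$,*

$$\Pi\big(\ell\le\varepsilon,\ |D|>v,\ |D'|>v'\big)\sim\tfrac12c\kappa^2\,\varepsilon^2\,(vv')^{-3/2},\tag{1.3}$$

*and the mean number of necks of length at least $\varepsilon$ in the sphere of unit area is asymptotic to a positive constant times $\varepsilon^{-4}$.*

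Equation (1.3) is the Jain–Mathur weight $(vv')^{-5/2}$ in integrated form.

That isometric cycles do not cross is known for finite planar graphs with unique shortest paths [11]. In the continuum, our main geometric input is the strong confluence theorem of Miller and Qian [12].

Section 1.2 collects the known facts that we use. Section 2 studies the geometry of necks and proves Theorems 1 and 2. The factorization is derived in Section 3 and applied in Section 4 to the statistics of baby universes. Section 5 lists some open questions. Appendix A proves three auxiliary facts by means of the Liouville field.

### 1.2. The Brownian sphere and labeled trees: reminders

Under the Brownian snake measure $\mathbf N$, an Itô excursion of duration $\sigma$ codes a real tree. The tree carries Brownian labels $Z$ that vanish at the root. We view contour times as points of a circle and call them *corners* of the vertices that they code.

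A *step* between corners $s$ and $t$ uses one of the two arcs $J$ that join them, and costs

$$Z_s+Z_t-2\min_JZ .\tag{1.4}$$

The distance $d$ is the infimum of the costs of chains of steps, moves between corners of one vertex being free. The quotient space is $S$, and its area measure is the image of Lebesgue measure. Let $z$ be the point of minimal label. We use the following facts.

- **(i)** The space $S$ is geodesic and homeomorphic to the sphere. Distinct vertices are identified only if a single step of zero cost joins them. Nonempty open sets have positive area, and rectifiable curves have zero area [2,3,13,14].
- **(ii)** The measure $\mathbf N$ is invariant under uniform re-rooting and under reversal of the contour. The sphere marked by the root and by $z$ is distributed as $\mathbf Q(dS)\,dx\,dz$, where $dx$ and $dz$ denote area [12,14]. This fixes the normalization of $\mathbf Q$. Multiplying distances by $\lambda$ and areas by $\lambda^4$ maps $\mathbf Q$ to $\lambda^{10}\mathbf Q$.
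- **(iii)** We have $d(x,z)=Z_x-\min Z$. Each corner launches a geodesic to $z$. At each lower level, this geodesic visits the next corner with that label, or equivalently the previous one. There are no other geodesics to $z$. A vertex that is not a leaf is identified with no other vertex and has one geodesic per corner. All other points have a unique geodesic to $z$, and they include the interior points of geodesics to $z$ [14].
- **(iv)** Let $\eta$ be any geodesic, and consider a closed segment of $\eta$ that avoids its endpoints. This segment is the only geodesic between its own endpoints. If geodesics $\eta_n$ converge uniformly to $\eta$, they contain the segment for all large $n$ [12, Theorems 1.1 and 1.3].
- **(v)** For $r>0$, both $\mathbf N(\min Z\le-r)$ and $\mathbf N[\sigma;\min Z>-r]$ are finite. This is read off the explicit two-point function [15].

Spaces with marked curves carry their usual Gromov–Hausdorff–Prokhorov–uniform Borel structure, and all measures are completed.

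## 2. Necks and the tree of universes

### 2.1. Convexity and absence of crossings

Suppose that there were infinitely many necks of length at least $\varepsilon$. Their lengths are at most twice the diameter of $S$. By the Arzelà–Ascoli theorem, a sequence $C_n$ of distinct necks would then converge uniformly to a neck $C$, of length $\ell$ say.

Cover $C$ by the middle halves of finitely many arcs of length $\ell/3$. Applying (iv) to each arc gives $C\subset C_n$ for large $n$. Both are Jordan curves, so $C_n=C$, a contradiction. In particular there are countably many necks.

Using only this countability, Appendix A proves the following facts.

- **(A1)** Almost every point is interior to sides of arbitrarily small diameter.
- **(A2)** Every geodesic between antipodal points of a neck lies in that neck. No neck has two sides of equal area.
- **(A3)** There is no $t>0$ such that, almost everywhere, all ratios of neck lengths belong to $e^{t\mathbb Z}$.

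Suppose that a geodesic with endpoints on a neck $C$ leaves $C$. Then one of its segments meets $C$ only at its two ends. By (A2), these ends are not antipodal. The shorter arc of $C$ between them therefore extends in both directions to a longer geodesic, and (iv) makes it the only geodesic between them. This is a contradiction, so $C$ is convex. The sides are convex too, since a path can leave a side only through $C$.

Now let another neck $C'$ meet the interior of a side $D$ of $C$. If $C'\not\subset D$, then $C'$ has an open arc in the interior of $D$ with distinct ends on $C$. One of the two arcs of $C'$ between these ends is a geodesic, and so lies in $C$. It must be the complementary arc, which gives $C'\subset D$ after all. This proves Theorem 1(a).

### 2.2. Mother and baby universes

Since necks do not cross, two sides whose union is not $S$ are nested or have disjoint interiors. This applies to any two baby universes, which are well defined by (A2).

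On a topological sphere, a Jordan curve of small diameter has a side of small diameter. A neck whose two sides have area at least $v>0$ thus has length bounded below, so there are finitely many such necks. It follows that a baby universe lies in finitely many others, and hence in a maximal one.

The mother universe contains the boundaries of the maximal baby universes. It is convex as an intersection of sides, and it has zero area by (A1). This completes the proof of Theorem 1.

The same argument applies inside any side $D$. Every side properly contained in $D$ lies in a maximal one, and the maximal ones $D_i$ have disjoint interiors. The remainder $U$ is convex and has zero area, so that

$$|D|=\sum_i|D_i| .\tag{2.1}$$

These objects depend only on the metric space $D$. Iterating the construction arranges all necks as the edges of a tree, whose vertices are the mother universe and the sets $U$.

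### 2.3. Necks as limits of isometric cycles

A limit of isometric cycles of positive length is clearly a neck. For the converse, fix a neck $C$ of length $\ell$. We compare loops in the Fréchet distance, that is, uniformly up to reparametrization.

We first show that, for small $\delta$, the only loop of $S$ of length at most $\ell$ within distance $\delta$ of $C$ is $C$ itself. On such a loop, take four points $x_j$ in cyclic order within $2\delta$ of $C(j\ell/4)$. By (iv) and compactness, every geodesic from $x_j$ to $x_{j+1}$ passes through $y_j=C((2j+1)\ell/8)$. The length of the loop is therefore at least

$$\sum_j\big(d(y_{j-1},x_j)+d(x_j,y_j)\big)\ge\ell .\tag{2.2}$$

Equality forces each $x_j$ to lie on the arc from $y_{j-1}$ to $y_j$, and the four parts of the loop to be geodesics. The loop is then $C$.

Let $C_n$ be a shortest closed walk of $G_n$ within distance $\delta$ of $C$. Joining approximations of the four points $C(j\ell/4)$ by geodesics gives a competitor of length $\ell+o(1)$. By compactness and the previous paragraph, $C_n$ converges to $C$ and its length tends to $\ell$.

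Suppose that infinitely many $C_n$ are not isometric. Then two of their vertices are joined by a geodesic shorter than both arcs of $C_n$. Along a subsequence, these geodesics converge to a geodesic with ends on $C$. By convexity this limit is an arc of $C$, possibly a point. Substitute the geodesic for the corresponding arc of $C_n$. The new closed walk is shorter and still converges to $C$, contradicting the choice of $C_n$.

Finally, let the $G_n$ be quadrangulations. Take a compact connected subset of the interior of a side of $C$. For large $n$, the vertices near this set are connected away from $C_n$, so they lie in one side of $C_n$. The sides therefore converge unless, along a subsequence, one side of $C_n$ stays within distance $o(1)$ of $C_n$.

In that case, send each vertex of that side to a nearest vertex of $C_n$, and each edge to a shortest arc of $C_n$. As $C_n$ is isometric, every face boundary is sent to a loop of length $o(1)$, which is contractible in $C_n$. We would obtain a retraction of a disk onto its boundary, which is impossible. This proves Theorem 2.

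## 3. Cutting the sphere along a neck

The labeled tree gives independence across geodesics directed towards $z$, but a neck is not a union of such geodesics. It almost is when $z$ is close to the neck: two geodesics then cover all of it except a short arc. We use this to show that $D$ depends on $D'$ only through $\ell$ and an arbitrarily small neighborhood of one boundary point. A zero-one law then removes the dependence on that neighborhood.

### 3.1. Conditioning on one side

Since $\Pi$ is infinite, we first construct a function $w>0$ such that

$$\Pi\big[(1+|D|)\,w(D')\big]<\infty .\tag{3.1}$$

Let $n_r(D')$ be the number of necks of length at least $r$ contained in $D'$. Fix a sphere and a point $y$ on no neck, and for each neck let $D'$ be the side containing $y$.

At most $k$ necks of length at least $r$ satisfy $n_r(D')\le k$. Indeed, choose one whose other side is minimal for inclusion; all of them then lie in its side $D'$. The sum of $2^{-n_r(D')}$ over necks of length at least $r$ is thus at most $\sum_kk2^{-k}=2$.

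By (v), there is a function $\chi>0$ with $\mathbf N[(1+\sigma)\chi(-\min Z)]<\infty$. By (ii), the functions

$$w_r(D')=\mathbf 1_{\ell\ge r}\,2^{-n_r(D')}\iint_{D'\times D'}\chi(d(y,y'))\,dy\,dy'$$

satisfy (3.1) with a bound independent of $r$. We take $w=\sum_k2^{-k}w_{1/k}$.

The marginal of $D'$ is therefore $\sigma$-finite. We fix a bounded measurable function $f$ and set

$$\Phi(D')=\Pi[f(D)\mid D'] .\tag{3.2}$$

Our aim is to show that $\Phi$ depends only on $\ell$.

### 3.2. Splitting a labeled tree at a saddle

A vertex $a$ with exactly two corners splits the tree into two subtrees $\omega_1,\omega_2$. We root them at $a$ and shift the labels so that they vanish there. Let $X(\omega_i)$ be the set of vertices whose ancestral line in $\omega_i$ has positive labels except at $a$. We call $a$ a *saddle* if both sets $X(\omega_i)$ have positive area. Such vertices were used in [16] to describe minimal separating loops.

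There is a $\sigma$-finite measure $\mathbf M$, invariant under contour reversal, such that

$$\mathbf N\Big[\frac1\sigma\sum F(\omega_1,\omega_2)\Big]=\iint F\;d\mathbf M\,d\mathbf M ,\tag{3.3}$$

where the sum runs over saddles and orderings of the two subtrees.

To see this, note that $x\in X(\omega_1)$ and $y\in X(\omega_2)$ exactly when $a$ is the unique minimum of the labels on the path from $x$ to $y$. By re-rooting at $x$, the left side of (3.3) equals

$$\mathbf N\Big[\int dy\ \frac{F(\omega_1,\omega_2)}{|X(\omega_1)|\,|X(\omega_2)|}\Big],$$

where the tree is split at the minimum between the root and $y$.

By Bismut's decomposition, the labels along this path form a Brownian motion run for a Lebesgue-distributed time. The subtrees on its two sides form Poisson processes of snakes. Cutting the Brownian path at its minimum gives two independent Brownian meanders, whose durations each have density proportional to $t^{-1/2}$ [17].

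Hence (3.3) holds with $\mathbf M$ defined, up to a constant, as follows: take a spine labeled by such a meander, graft the Poisson subtrees, weight by $1/|X|$, and forget the spine. The sets where $|X|>\delta$ and $\sigma<1/\delta$ have finite mass, so $\mathbf M$ is $\sigma$-finite.

The corners of $a$ launch two geodesics $\beta_1,\beta_2$. We let $\beta_1$ start from the corner where the contour enters $\omega_2$. They merge at a point $m$, at distance

$$L=\min\big(-\min_{\omega_1}Z,\,-\min_{\omega_2}Z\big)$$

from $a$. By (i), the images $R_1,R_2$ of the two subtrees meet exactly along the Jordan curve $\Gamma=\beta_1[0,L]\cup\beta_2[0,L]$. They are therefore the two closed disks bounded by $\Gamma$.

We need the usual locality property of such slices (compare [2,18]). Define $d_i$ by allowing only steps whose arc lies in the contour of $\omega_i$, and by identifying the first and last visits of each level at or below $-L$. This is a function of $(\omega_i,L)$.

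A step whose arc passes through a corner of $a$ can be replaced, at no extra cost, by such steps joined at points of $\Gamma$. Moreover, a chain that leaves $R_i$ through $\beta_j$ and returns through $\beta_j$ can be replaced by one step along $\beta_j$. Thus $d=d_i$ locally on $R_i\setminus\{a,m\}$. Consequently $R_i$, with its intrinsic distance, area and boundary geodesics, is a function of $(\omega_i,L)$.

Prescribing $L$ and the region that contains $z$ imposes separate conditions on $\omega_1$ and $\omega_2$. Therefore, *under $\mathbf M\otimes\mathbf M$, the regions $R_1$ and $R_2$ are independent given $L$ and the region containing $z$.*

### 3.3. Covering a neck by two geodesics

Let $C$ be a neck with sides $D,D'$. Let $z$ be interior to $D'$ and such that (iii) applies to it, as is the case for almost every $z$. For $a\in C$, we call $(z,a)$ *good* if:

- exactly two geodesics join $a$ to $z$, and they leave $a$ along $C$ in opposite directions;
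- they follow $C$ for a length at least $9L/10$, where $L$ is the distance from $a$ to their merging point.

By convexity, this is a property of $(D',z,a)$ alone.

For a good pair, the curve $\Gamma$ formed by the two geodesics bounds a closed disk $O\subset D'$. Let $K$ be what remains of $D'$ after removing the open disk bounded by $\Gamma$. It consists of the circle $C$ with a possibly degenerate geodesic triangle attached. We regard $K$ as a length space, with its area, the parametrization of $C$, the two curves forming $\Gamma$, and the point $z$ if it lies in $K$. The other side of $\Gamma$ is $B=D\cup K$.

We make three observations.

**(a) Points close to the neck give good pairs.** Let $u=C(0)$ and fix $0<\eta<\ell/100$. The only geodesics from $u$ to $C(\ell/2)$ are the two halves of $C$. By (iv) and compactness, if $z$ is close enough to $u$ and $t$ is close enough to $\ell/2$, every geodesic from $z$ to $C(t)$ passes through $C(\eta)$ or $C(-\eta)$, and then follows $C$. Hence

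$$d(z,C(t))=\min\big\{d(z,C(\eta))+t-\eta,\ \ d(z,C(-\eta))+\ell-t-\eta\big\}.\tag{3.4}$$

The two terms agree at a single $t$, which is within $d(z,u)$ of $\ell/2$. Put $a(z)=C(t)$. The geodesics from $C(\pm\eta)$ to $z$ are unique by (iii), so $(z,a(z))$ is good.

As $\eta$ is arbitrary, the triangle shrinks to $u$ when $z\to u$. So, given any neighborhood of $u$ in $D'$, the corresponding space $K(z)$ is determined by $\ell$, by $z$ and by that neighborhood, once $z$ is close enough to $u$. The same holds near any other point of $C$.

**(b) In a good pair, $a$ is a saddle.** By (iii), $a$ has two corners in the tree associated with $z$. Take $v_j=\beta_j(\eta)\in C$ with $\eta$ small, so that $d(v_1,v_2)=2\eta$.

Let $b\ne a$ tend to $a$ along a path of the tree. Then $b$ has two corners that tend to those of $a$. The geodesics that they launch eventually pass through $v_1$ and $v_2$, so

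$$2\eta\le d(b,v_1)+d(b,v_2)=2\eta+2(Z_b-Z_a).$$

Equality would put $b$ on the arc of $C$ from $v_1$ to $v_2$ through $a$. This is excluded by (iii), since $b$ is not a leaf. Thus $Z_b>Z_a$ on an initial part of any path from $a$. Each set $X(\omega_i)$ then contains a small ball of the tree, and so has positive area.

**(c) The region $B$ determines $C$, $D$ and $K$.** The two points $\beta_j(9L/10)$ are at distance at most $L/5$. The arc of $C$ that joins them through $a$ has length $9L/5$. The other arc is therefore the unique geodesic between them, in $S$ and hence in $B$. This recovers $C$ from $B$. Then $D$ is the disk that $C$ bounds in $B$, and $K$ is the complement of its interior.

We now consider the measure

$$\Pi^*=\Pi(dD,dD')\,dz\sum_a\mathbf 1_{(z,a)\text{ good}}\ \delta_a .$$

The added marks depend only on $D'$, so

$$\Pi^*[f(D)\mid D',z,a]=\Phi(D').$$

We compute this conditional expectation in a second way. By (ii), $\mathbf Q(dS)\,dz$ corresponds to $\sigma^{-1}\mathbf N$. By (b), (c) and (3.3), we may therefore build $\Pi^*$ from $\mathbf M\otimes\mathbf M$ as follows:

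1. Set $B=R_1$ and $O=R_2$.
2. Restrict to the event that the recipe of (c) yields a Jordan curve $C$, that $C$ is a neck, and that $(z,a)$ is good.
3. Choose a uniform origin on $C$. By invariance under contour reversal, we may direct $C$ along $\beta_1$.

The event in step 2 is the intersection of a condition on $B$ and a condition on $(K,O)$. Indeed, the recipe depends only on $B$. A rectifiable Jordan curve is a neck exactly when neither side contains a shortcut, as one sees by replacing the excursions of a path by arcs of the curve. The absence of a shortcut in $D$ depends only on $B$.

The absence of a shortcut in $D'$, and goodness, depend only on the intrinsic geometry of $(D',z,a)$. This geometry is obtained by gluing $K$ to $O$ along $\Gamma$, because any path can be shortened so as to meet each of the two geodesics in a connected set.

Now $K$ determines $L$ and the region containing $z$. By the independence found in Section 3.2, disintegrating over $K$ gives

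$$\Pi^*[f(D)\,g(D',z,a)]=\int\nu(dK)\,\mu_K(f)\,\rho_K(g).$$

Here $\mu_K$ integrates over $D$ and $\rho_K$ over $O$. To perform the disintegration, one first tilts $\mathbf M$ by a positive integrable function.

By Section 3.1, $\mu_K(1)$ is finite $\Pi^*$-almost everywhere. Set $\varphi(K)=\mu_K(f)/\mu_K(1)$. Since $K$ is a function of $(D',z,a)$, we obtain

$$\Phi(D')=\varphi(K)\qquad\Pi^*\text{-almost everywhere.}\tag{3.5}$$

Let $\mathfrak g$ be the *germ* of $D'$ at $u=C(0)$. Two spaces have the same germ if some neighborhoods of their origins are isometric, with matching areas and boundary parametrizations. Average $\varphi(K(z))$ over the points $z\in D'$ within distance $r$ of $u$, and let $r\to0$. By (a), the limit is a function $\Psi(\mathfrak g,\ell)$, which we set to zero wherever the construction or the limit fails. Equation (3.5) becomes

$$\Phi(D')=\Psi(\mathfrak g,\ell)\qquad\Pi\text{-almost everywhere.}\tag{3.6}$$

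### 3.4. A zero-one law along geodesics

To study $\mathfrak g$, we use the same representation with $z$ far from $u$. Restrict $\Pi^*$ to the event that $u=\beta_1(h)$ with $0<h<9L/10$. For almost every $(D,D')$, this event holds for a set of points $z$ of positive area, namely those close to $C(\ell/4)$. A property of $(D,D')$ that holds almost everywhere for the restricted measure thus holds $\Pi$-almost everywhere.

Under the restricted measure, the law of $(\omega_1,\omega_2,h)$ is absolutely continuous with respect to $\mathbf M\otimes\mathbf M\otimes dh$. Moreover, $\mathfrak g$ is the germ of $R_2$ at $\beta_1(h)$, and $\ell$ is a function of $(\omega_1,L)$. We extend this function arbitrarily where it is undefined.

Fix $h$, and condition on $\omega_1$, on the spine of $\omega_2$, and on $\omega_2$ reaching the level $-h$. We may ignore the positive weight $1/|X|$, and so work under a probability measure. We argue on the event $h<L$.

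Let $\tau$ be the first corner of $\omega_2$ with label $-h$. It codes $\beta_1(h)$, and it is a leaf by (iii). For almost every $h$, the labels go below $-h$ immediately after $\tau$. By (i), $\tau$ is then the only corner of $\omega_2$ that codes this point.

For $0<\varepsilon<h$, let $\omega^\varepsilon$ be the subtree of descendants of the first ancestor of $\tau$ with label $-h+\varepsilon$. Its contour interval contains $\tau$ in its interior and shrinks to $\tau$ as $\varepsilon\to0$. Near $\beta_1(h)$, chains of small $d_2$-cost use only corners close to $\tau$. Therefore *$\mathfrak g$ is a function of $\omega^\varepsilon$, for every $\varepsilon$.* (The local geometry at a point of a geodesic is studied in detail in [19].)

We now apply the special Markov property [20, Appendix] to the subtrees grafted on the spine. Stop every ancestral line when it first hits $-h+\varepsilon$. Given the stopped tree, the subtrees beyond the stopping points form a Poisson process indexed by the exit local time, with intensity the snake measure started at $-h+\varepsilon$.

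The tree $\omega^\varepsilon$ is the first of these subtrees to reach $-h$. Shifted by $h$, it thus has the law of a snake started at $\varepsilon$ and conditioned to hit $0$. It is independent of the $\sigma$-field $\mathcal G_\varepsilon$ generated by the rest of the tree and its point of attachment. In particular,

$$\psi(\ell)=\mathbb E[\Psi(\mathfrak g,\ell)],\qquad \ell>0\text{ fixed},$$

depends neither on $h$ nor on our conditioning.

As $\varepsilon\to0$, the $\sigma$-fields $\mathcal G_\varepsilon$ increase and generate the whole tree. Let $\ell_\varepsilon$ be the value of $\ell$ computed from the minimum of $\omega_2$ outside $\omega^\varepsilon$. It is $\mathcal G_\varepsilon$-measurable, and it equals $\ell$ for all small $\varepsilon$. For bounded $\mathcal G_{\varepsilon_0}$-measurable $W$ and $\varepsilon<\varepsilon_0$, independence gives

$$\mathbb E[W\,\Psi(\mathfrak g,\ell_\varepsilon)]=\mathbb E[W\,\psi(\ell_\varepsilon)].$$

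Letting $\varepsilon\to0$ and then $\varepsilon_0\to0$ shows that $\Psi(\mathfrak g,\ell)=\psi(\ell)$ almost surely. With (3.6), we conclude that

$$\Pi[f(D)\mid D']=\psi(\ell).\tag{3.7}$$

### 3.5. Factorization

Apply (3.7) to a countable determining family of functions $f$. The conditional law of $D$ given $D'$ is then a probability kernel $\mathbf H_\ell$ that depends only on $\ell$. Since $\Pi$ is symmetric in the two sides, we have for $f,g\ge0$

$$\Pi[f(D)g(D')]=\Pi[\mathbf H_\ell(f)\,g(D')]=\Pi[\mathbf H_\ell(f)\,\mathbf H_\ell(g)].$$

Thus $\Pi=\int\pi(d\ell)\,\mathbf H_\ell\otimes\mathbf H_\ell$, where $\pi$ is the marginal of $\ell$. This marginal is $\sigma$-finite by (3.1) and nonzero by (A1).

By the scaling in (ii), the measure $\ell^{10}\pi(d\ell)$ is invariant under dilations. It therefore equals $c\,d\ell/\ell$ with $0<c<\infty$. Scaling also shows that, for each $\lambda$ and almost every $\ell$, the law $\mathbf H_{\lambda\ell}$ is the dilation of $\mathbf H_\ell$ by $\lambda$. By Fubini's theorem, almost all the $\mathbf H_\ell$ are dilations of a single law $\mathbf H$. This proves Theorem 3.

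## 4. Statistics of baby universes

### 4.1. The branching property

Consider pairs of sides $D_1\subset D$ such that $D_1$ is maximal among the sides properly contained in $D$. Let $D_1'$ be the side complementary to $D_1$. The possible choices of $\partial D$, and the geometry outside $D_1$, are determined by $D_1'$. If we sum over such pairs under $\mathbf Q$, Theorem 3 applied to $\partial D_1$ shows that $D_1$ has law $\mathbf H_{\ell_1}$ given all these data.

Now apply Theorem 3 to $\partial D$ in the same sum, and rescale its length to $1$. Rank the $D_i$ by decreasing perimeter, breaking ties at random. We find that under $\mathbf H$, each $D_i$ has law $\mathbf H_{\ell_i}$ given the complement of its interior. This complement determines $U$ and all the other $D_j$. Applying the statement successively to $D_1,D_2,\dots$ gives Theorem 4(a).

### 4.2. The exponents 4 and 6

Equations (3.1) and (1.2) show that $\mathbf H[V]<\infty$. Taking expectations in (2.1) gives $\mathbf H[V]=\Lambda(4)\,\mathbf H[V]$, so $\Lambda(4)=1$.

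The relation between the two necks of Section 4.1 is symmetric: $D_1$ is maximal in $D$ exactly when $D'$ is maximal in $D_1'$. Sum $g(\ell)(\ell_1/\ell)^s$ over these pairs, for $g\ge0$, and apply (1.2) first to one neck and then to the other. We get

$$\Lambda(s)\int g(\ell)\,\frac{d\ell}{\ell^{11}}=\int\frac{d\ell}{\ell^{11}}\ \mathbf H\Big[\sum_ig(\ell\,\ell_i)\,\ell_i^{-s}\Big]=\Lambda(10-s)\int g(\ell)\,\frac{d\ell}{\ell^{11}} .\tag{4.1}$$

Hence $\Lambda(s)=\Lambda(10-s)$ and $\Lambda(6)=1$, which is Theorem 4(b).

### 4.3. The area of a hemisphere

We use a renewal argument along the line of descent of a marked point, as is classical for equations such as (2.1); compare [21].

Weight a hemisphere by its area and mark a uniform point $x$. By Theorem 4(a), the lengths of the successive necks around $x$ have independent ratios, distributed as a variable $Y$ with

$$\mathbb E[g(Y)]=\mathbf H\Big[\sum_i\ell_i^4\,g(\ell_i)\Big].$$

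The law of $\log Y$ is non-arithmetic by (A3), since any two necks are joined by a finite path in the tree of Section 2.2. As $\mathbb E[Y^2]=\Lambda(6)=1$, Jensen's inequality gives $\mu=-\mathbb E[\log Y]\in(0,\infty]$.

Under $\mathbf N$, call the two marked points $x$ and $y$. The necks that separate them form a chain, which is infinite in both directions and accumulates only at $x$ and $y$. Let $n(J)$ be the number of these necks whose length lies in $J$ and whose side containing $y$ has area greater than $1$. With $G(v)=\mathbf H[V;V>v]$, Theorem 3 gives

$$\mathbf N[n(J)]=c\,\mathbf H[V]\int_J\ell^{-2}\,G(\ell^{-4})\,\frac{d\ell}\ell .\tag{4.2}$$

We evaluate the left side in another way. Going from $y$ to $x$, consider the first neck whose side containing $y$ has area greater than $1$. It exists exactly when $\sigma>1$, an event of finite measure. Being this first neck is a property of that side and of $y$. By Theorem 3, the other side is therefore an area-weighted hemisphere with a uniform point $x$.

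From this neck on, the logarithms of the lengths form a random walk with step $\log Y$. The mean number of visits of this walk to an interval of given length is bounded. Blackwell's renewal theorem [22] and dominated convergence give

$$\lim_{\varepsilon\to0}\mathbf N\big[n([\varepsilon,\varepsilon e^t])\big]=\frac t\mu\,\mathbf N(\sigma>1).\tag{4.3}$$

It remains to exclude $\mu=\infty$. We use the Brownian plane, which is scale invariant. With probability arbitrarily close to $1$, it can be coupled with the pointed sphere of unit area so that small balls around the marked points are isometric [23].

Consider the event that the marked point is interior to a disk of diameter at most $A\varepsilon$, bounded by a neck of length at least $\varepsilon/A$. In the plane, its probability does not depend on $\varepsilon$. It is positive for large $A$, by (A1) and the coupling. In the sphere, its probability therefore has a positive limit as $\varepsilon\to0$. On $\{2<\sigma<3\}$, such a neck is counted by $n([\varepsilon/A,2A\varepsilon])$, apart from an event of vanishing measure. So the limit (4.3) is positive, and $\mu<\infty$.

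We now compare (4.2) with (4.3). As $G$ is monotone and $t$ can be taken arbitrarily small, $v^{1/2}G(v)$ converges to a finite positive limit, which we call $3\kappa$. Then

$$\mathbf H(V>v)=\frac{G(v)}v-\int_v^\infty\frac{G(u)}{u^2}\,du\sim\kappa\,v^{-3/2},\tag{4.4}$$

which is Theorem 4(c).

### 4.4. Counting necks

By (1.2), the left side of (1.3) equals

$$c\int_0^\varepsilon\mathbf H(V>v\ell^{-4})\,\mathbf H(V>v'\ell^{-4})\,\frac{d\ell}{\ell^{11}} .$$

Inserting (4.4) gives (1.3).

Let $F(\varepsilon)$ be the mean number of necks of length at least $\varepsilon$ in the sphere of unit area. Write $b\,v^{-7/2}$ for the density of the area under $\mathbf Q$. Counting these necks in all spheres of area greater than $1$, first by scaling and then by (1.2), gives

$$\frac{4b}{\varepsilon^{10}}\int_0^\varepsilon t^9F(t)\,dt=\frac c2\int_\varepsilon^\infty\mathbf H\otimes\mathbf H(V+V'>\ell^{-4})\,\frac{d\ell}{\ell^{11}}\sim\frac{c\kappa}{4\varepsilon^4}.$$

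Here we used that, by (4.4), the tail of $V+V'$ is asymptotically twice that of $V$. Since $F$ is monotone, it follows that

$$F(\varepsilon)\sim\frac{3c\kappa}{8b}\,\varepsilon^{-4}.\tag{4.5}$$

This completes the proof of Theorem 4.

## 5. Discussion and conclusion

The cycles of length 2 that bound minbus are the shortest isometric cycles of a quadrangulation. Longer isometric cycles may overlap on the lattice, but Theorems 1 and 2 show that their crossings disappear in the scaling limit. Cutting along all of them thus provides the canonical rule asked for in [1] at the scale $n^{1/4}$.

Two features of the minbu decomposition survive at this scale: the pieces are independent given the necks, and the area exponent is $5/2$. The mother universe, on the other hand, changes. It no longer carries a third of the area, and becomes a convex set of zero area.

We have not computed the constants $c$ and $\kappa$, the law of $V$, or the full function $\Lambda$. The Hausdorff dimension of the mother universe also remains unknown. It is natural to compare it with the infimum of the values of $s$ for which $\Lambda(s)$ is finite.

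Finally, the definition of a neck makes sense for surfaces coupled to matter, and the proof of (A1) applies to every subcritical Liouville metric. Section 3 relies on the labeled tree, however, and we do not expect (1.2) to remain exact in the presence of matter.

## Appendix A

We prove (A1)–(A3). Sample three points from the area measure. Up to normalizing constants, the sphere under $\mathbf Q$ can then be realized on the Riemann sphere, with these points at $0,1,\infty$, by the Liouville metric and measure of a field $h$ with $\gamma=\sqrt{8/3}$ [24,25,26].

The field $h$ is the sum of a whole-plane Gaussian free field, a deterministic function, and an independent constant with an exponential density on $\mathbb R$. Near $0$, the deterministic function is $-\gamma\log|\cdot|$ plus a smooth function. We use three standard properties.

- The metric induces the usual topology, is locally determined by the field, and is covariant under dilations of the plane [25].
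- Adding a continuous function $\phi$ to the field multiplies the length element by $e^{\xi\phi}$, where $\xi=\gamma/4$, and the area element by $e^{\gamma\phi}$ [25].
- Adding a smooth compactly supported function gives an equivalent law, by the Cameron–Martin theorem.

**Proof of (A1).** First let $h$ be a whole-plane free field minus $\gamma\log|\cdot|$. Let $A$ be the closed annulus of radii $1/2$ and $2$. Let $\phi\ge0$ be smooth, supported in the interior of $A$, and equal to $1$ near the unit circle. For the field $h-M\phi$, let $C$ be a shortest loop in $A$ with nonzero winding number.

The length of $C$ tends to $0$ as $M\to\infty$, while lengths outside the support of $\phi$ are unchanged. So for large $M$, the loop $C$ meets this support, and its distance to $\partial A$ exceeds its length. A shortcut between two of its points would then stay in $A$. Together with one of the two arcs of $C$, it would form a shorter loop with nonzero winding number. Hence $C$ is a neck.

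By equivalence of laws, $A$ contains a neck surrounding $0$ with some probability $p>0$ for $h$ itself. The field is scale invariant modulo additive constants, which do not affect necks. Every annulus $rA$ therefore contains such a neck with probability $p$, and arbitrarily small necks surround $0$ with probability at least $p$.

This last event depends only on the field modulo constants in arbitrarily small neighborhoods of $0$. By tail triviality of the free field, it has probability $1$. Local absolute continuity transfers the conclusion to the sphere, where $0$ is a point sampled from the area.

**Proof of (A2).** Fix a smooth compactly supported $\phi\ge0$, not identically zero, and put $h_s=h+s\phi$. Call $s$ *bad* if $h_s$ has a neck $C$ that avoids the support of $\phi$ and satisfies one of the following:

- a geodesic between antipodal points of $C$ meets $\{\phi>0\}$;
- the sides of $C$ have equal areas, and one of them contains the support of $\phi$.

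Increasing $s$ does not decrease distances and does not change lengths along $C$. So $C$ is also a neck for $h_q$, for every rational $q>s$. Almost everywhere, all these fields have countably many necks, by Section 2.1. Only countably many curves $C$ can therefore occur.

For a given curve, the first condition holds for at most one $s$, because any decrease of $s$ turns the geodesic into a strict shortcut. The second also holds for at most one $s$, because the area of one side is strictly increasing in $s$ and that of the other is constant.

The bad values thus form a countable set. By Fubini's theorem and equivalence of laws, $s=0$ is almost everywhere not bad. Letting $\phi$ run over bump functions on all rational disks gives (A2).

**Proof of (A3).** Suppose that all ratios belong to $e^{t\mathbb Z}$ almost everywhere. Take a smooth compactly supported $\phi$ equal to $t/(2\xi)$ near $0$ and to $0$ near $1$. By equivalence of laws, all ratios for $h+\phi$ also belong to $e^{t\mathbb Z}$.

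By (A1), arbitrarily small necks surround both $0$ and $1$. If they are small enough, they remain necks for $h+\phi$. The ratio of their lengths is then multiplied by $e^{t/2}$, a contradiction.
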